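\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Trapping Scaling in Plasmas]{Trapping scaling for the two-stream and bump-on-tail instabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional electrostatic Vlasov--Poisson equation near a generic threshold of linear instability. If $\gamma$ is the small growth rate, we prove that the electric field of a generic small perturbation grows to order $\gamma^2$ and remains bounded by $C\gamma^2$ for a further time of order $\gamma^{-2}$. In the limit $\gamma\to0$, the rescaled field is bounded for all rescaled times and does not decay. This establishes the trapping scaling predicted in plasma physics. No symmetry of the equilibrium is assumed, and no bounds on derivatives of the perturbation are required.
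\end{abstract}

\maketitle

\section{Introduction}

The saturation of a single unstable wave is one of the oldest nonlinear problems in the theory of collisionless plasmas. Just beyond the stability threshold found by Penrose \cite{Pen}, a homogeneous equilibrium has a mode with a small growth rate $\gamma$, and one asks how large the electric field $E$ becomes. Arguments based on particle trapping \cite{FBR,OWM} predict $E\sim\gamma^2$, a law known as trapping scaling. Simon and Rosenbluth \cite{SR} obtained instead $E\sim\gamma^{1/2}$, as in a Hopf bifurcation. Simulations \cite{Den} support the first answer. Crawford \cite{Cr} derived it from a formal expansion on the unstable manifold, and it underlies the matched asymptotics leading to the single-wave model \cite{dCN,BMT}. We refer to \cite{BMT,BMY} for the history.

These expansions give no bound on the solution. In the rigorous literature, nonlinear instability is known for a fixed unstable equilibrium \cite{GS,HH,BEH}, and Landau damping for a fixed stable one \cite{MV}, with counterexamples at low regularity \cite{LZ}. None of these results is uniform at the threshold, and to our knowledge the saturation level in the plasma problem has not been determined rigorously.

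In this paper we prove trapping scaling for the Vlasov--Poisson equation at a generic threshold. The field reaches order $\gamma^2$, it does not exceed this order during the next $c/\gamma$ bounce periods, and in the scaling limit it does not die out. We also show that on either side of the threshold a wave whose bounce frequency is large compared with the linear rate keeps its amplitude. This is the effect predicted by O'Neil \cite{ON}.

Our starting point is an idea of Frank, Hainzl, Schlein and Seiringer \cite{FHSS} for the Bogoliubov--de-Gennes equations. There, a conserved free energy controls everything except the order parameter, which is then pinned down by the conservation of the spectrum in a thin shell around the Fermi sphere. For us the shell consists of the particles resonant with the wave, and the spectrum is replaced by the distribution function of the phase-space density. That such Casimir constraints change critical exponents was observed, at a formal level, for mean-field models in \cite{OPY}.

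The main obstacle is that an unstable plasma has no suitable free energy. The equilibrium is not monotone, and the energy--Casimir form of \cite{KO} has infinitely many directions of either sign. We replace it by a different quadratic invariant of the linearized equation, which is positive up to one complex direction. It is related to the diagonalizing transform of Morrison and Pfirsch \cite{MP}. The new point is that this invariant is a fixed multiplication operator plus an operator with Lipschitz kernel, uniformly across the threshold. This makes it almost conserved by the nonlinear flow. Decay after saturation is excluded by a rigidity argument in the spirit of Hopf \cite{Hopf} and of Bialy and Polterovich \cite{BP}.

\section{Model and Main Results}

Let $x\in\T=\R/2\pi\Z$ and $v\in\R$. The electron density $f$ solves $\partial_tf+v\partial_xf+E\partial_vf=0$, and the ions form a fixed neutralizing background. Writing $f=F(v)+g$, we have
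\begin{equation}\label{VP}
\partial_tg+v\partial_xg+EF'=-E\partial_vg,\qquad \partial_xE=\rho:=\int g\,dv,\qquad \int_\T E\,dx=0 .
\end{equation}
Initial data $g(0)$ are real Schwartz functions on $\T\times\R$ with integral zero. It is classical that the solution is global and stays in this class. The Fourier coefficients in $x$ satisfy
\begin{equation}\label{modes}
\partial_t\hat g_k+ikL_k\hat g_k=-(E\partial_vg)^\wedge_k,\qquad L_ku=vu-k^{-2}F'\int u\,dv,
\end{equation}
where the term $ikL_k\hat g_k$ is absent for $k=0$. We use the norms
\[
\|u\|^2=\int(1+v^2)|u|^2dv,\qquad \|g\|^2=\sum_{k\in\Z}\|\hat g_k\|^2 .
\]
Note that $\|u\|_{L^1}\le C\|u\|$ and $\|E\|_\infty\le C\|g\|$.

Let $\cC u(z)=\int u(v)(v-z)^{-1}dv$ be the Cauchy transform. Its boundary values on $\R$ are $\cC_\pm u=Hu\pm i\pi u$, where $H$ is the principal value integral. We have $|\cC u|\le C\|u\|_{H^1}$. For Schwartz functions $u$, $\cC u$ is smooth up to the boundary of each half-plane, and all its derivatives are $O((1+|z|)^{-1})$. The non-real eigenvalues of $L_k$ are the zeros of the dielectric function
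\[
D_k=1-k^{-2}\,\cC F' .
\]

We consider equilibria $F=F_\eps$ depending continuously, in the Schwartz topology, on a small real parameter $\eps$. We make two assumptions.
\begin{itemize}
\item[(A1)] $F'(v)=v\,m(v)$, with $m(0)>0$ and $\int m\,dv=1+\eps$.
\item[(A2)] For $\eps=0$, the only zero of $D_k(z)$ with $k\ge1$ and $\im z\ge0$ is $(k,z)=(1,0)$.
\end{itemize}
Thus one mode is marginal, its phase velocity is a non-degenerate local minimum of $F$, and we work in the frame in which this minimum is at rest.

This is the generic way in which a profile $G$ loses stability as the period grows. Indeed, suppose that $\int G'(v)(v-u)^{-1}dv$ attains its maximum $k_c^2>0$ over the critical points $u$ of $G$ at a single point, a non-degenerate local minimum of $G$. By the open mapping theorem, $k_c^2$ is the largest real value of $\cC G'$ in the closed upper half-plane, and it is attained only at that point. After a Galilean shift and a rescaling, the problem with period $2\pi/k$ then satisfies (A1) and (A2) with $1+\eps=k_c^2/k^2$. An explicit example is $F_\eps=(1+\eps)(1+4v^2)e^{-v^2}/(2\sqrt\pi)$.

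With $M=\cC m$ we have\footnote{The letters $c$ and $C$ stand for positive constants that may change from line to line. Unless stated otherwise they depend only on the family $F_\eps$, and $|\eps|$ is assumed small.}
\begin{equation}\label{D1}
D_1(z)=-\eps-zM(z),\qquad \im M(i0)=\pi m(0)\ge c .
\end{equation}
By (A2), $|D_k|\ge c$ in the closed upper half-plane for $k\ge2$. The same holds for $D_1$ outside any fixed neighborhood of $0$. For $\eps>0$, the contraction principle applied to $z=-\eps/M(z)$ gives a unique zero of $D_1$ in the upper half-plane,
\[
z=-\eps/M(i0)+O(\eps^2),\qquad \gamma:=\im z .
\]
The growth rate $\gamma$ is comparable to $\eps$ and to $|z|$.

At $\eps=0$, the function $e^{ix}m(v)$ is a stationary solution of the linearized equation. We split off this mode by writing
\begin{equation}\label{dec}
g=\psi(x)m(v)+r,\qquad \psi=\alpha e^{ix}+\bar\alpha e^{-ix},\qquad \alpha=\frac{\hat\rho_1}{1+\eps}.
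\end{equation}
Then $\int\hat r_1dv=0$, the norm $\|g\|$ is comparable to $|\alpha|+\|r\|$, and
\begin{equation}\label{Eal}
\|E\|_\infty\ge(1+\eps)|\alpha|,\qquad \|E+(1+\eps)\partial_x\psi\|_\infty\le C\|r\| .
\end{equation}

Our first result holds for both signs of $\eps$. The parameter $h$ plays the role of the bounce frequency.

\begin{theorem}\label{thm1}
There are $\eta_0,C>0$ with the following property. Let $0<h^{1/2}\le\eta\le\eta_0$, and assume that
\[
|\eps|\le\eta^2h,\qquad |\alpha(0)|\le h^2,\qquad \|r(0)\|\le\eta h^{5/2}.
\]
Then, for $0\le t\le\eta h^{-2}$,
\begin{equation}\label{claim}
\Big||\alpha(t)|^{5/4}-|\alpha(0)|^{5/4}\Big|+\|r(t)\|\le C\eta h^{5/2}.
\end{equation}
\end{theorem}

Taking $\eta=\eta_0$ and $h=|\eps|/\eta_0^2$, we see that every perturbation with $\|g(0)\|\le c|\eps|^{5/2}$ satisfies $\|E(t)\|_\infty\le C\eps^2$ for $t\le c\eps^{-2}$. Taking instead $h=|\eps|/\eta^2$ with $\eta$ small and fixed, and $g(0)=2h^2m(v)\cos x$, we find $|\alpha(t)|=h^2(1+O(\eta))$ up to times $\eta^5\eps^{-2}$. Linear theory predicts growth or Landau damping on the much shorter time scale $|\eps|^{-1}$.

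For $\eps>0$ we define
\[
N=|\alpha|+\gamma^{-1/2}\|r\|,\qquad A_+=\int\frac{\hat g_1(v)}{v-z}\,dv .
\]
The number $A_+$ is, up to normalization, the coefficient of the growing mode. The next two theorems are our statement of trapping scaling.

\begin{theorem}\label{thm2}
There are $c,C>0$ such that the following holds for all small $\eps>0$. If
\begin{equation}\label{generic}
0<N(0)^2\le c\gamma^2|A_+(0)|,
\end{equation}
then there is a time $t_*=\gamma^{-1}\big(\log(\gamma^2/|A_+(0)|)+O(1)\big)$ such that
\[
c\gamma^2\le\|E(t_*)\|_\infty\le\sup_{0\le t\le t_*+c\gamma^{-2}}\|E(t)\|_\infty\le C\gamma^2 .
\]
\end{theorem}

\begin{theorem}\label{thm3}
Consider a sequence of solutions as in Theorem \ref{thm2}, with $\eps\to0$ and $N(0)/\gamma^2\to0$. Along a subsequence,
\[
\gamma^{-2}E(t_*+\tau/\gamma,x)\to-\partial_x\Phi(\tau,x),\qquad \Phi=a(\tau)e^{ix}+\overline{a(\tau)}e^{-ix},
\]
locally uniformly on $\R\times\T$. Every such limit satisfies
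\[
c\le\limsup_{\tau\to+\infty}|a(\tau)|\le\sup_{\tau\in\R}|a(\tau)|\le C,
\]
with $c,C>0$ independent of the sequence.
\end{theorem}

Condition \eqref{generic} holds for all sufficiently small non-zero multiples of any perturbation with $A_+\ne0$. In particular, the perturbation may be arbitrarily small compared with $\gamma$, as in Crawford's setting. We stress that for fixed $\gamma$ we make no claim beyond the time $t_*+c\gamma^{-2}$. Nor do we claim that the wave converges to a stationary one.

\begin{proof}[Proof of Theorem \ref{thm1}]
We proceed in four steps. The first two concern only the linearized equation.

\medskip
{\it Step 1. A quadratic invariant.} Fix $v_0>0$ such that $m\ge c$ on $[-2v_0,2v_0]$. Let $0\le\chi\le1$ be smooth, supported in this interval and equal to $1$ on $[-v_0,v_0]$. Put
\[
w=\chi/m+(1-\chi)(1+v^2).
\]
Then $w$ is comparable to $1+v^2$, and $|w'|\le Cw$. For a smooth real function $b$, let $K_b$ be the integral operator with the symmetric kernel
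\[
K_b(v,v')=\frac{b(v)-b(v')}{v-v'} .
\]

Fix $k\ge1$, and abbreviate $\kappa=k^{-2}$ and $D=D_k$. The boundary values of $D$ are $D_\pm=1-\kappa HF'\mp i\pi\kappa F'$. Let $y=wF'$ if $k\ge2$, and $y=wF'-v$ if $k=1$. In the second case $y$ vanishes on $[-v_0,v_0]$. Hence, in both cases, $y/D_\pm$ is smooth and $\xi=yF'/|D_+|^2$ is a Schwartz function, uniformly in $\eps$ and $k$. Define
\begin{equation}\label{defb}
b=-\kappa y\re(1/D_+)+\kappa^2H\xi=-\kappa y/D_\pm+\kappa^2\cC_\pm\xi .
\end{equation}
Set $b_k=b$ for $k\ge2$ and $b_1=b-v$. Since $|b_k'|+|b_k''|\le Ck^{-2}$, we have
\begin{equation}\label{Kbd}
|K_{b_k}(v,v')|+|\partial_vK_{b_k}(v,v')|\le Ck^{-2}.
\end{equation}
We define $W_{\pm k}=w+K_{b_k}$, $W_0=w$, and
\[
q_k(u)=\int\bar u\,W_ku\,dv,\qquad Q(g)=\sum_{k\in\Z}q_k(\hat g_k).
\]

We claim that
\begin{equation}\label{WF}
\kappa W_kF'=-b_k .
\end{equation}
The function $B=-\kappa^2D\,\cC\xi$ is holomorphic off $\R$ and vanishes at infinity. By \eqref{defb}, $D_\pm b+B_\pm=-\kappa y$. Subtracting these two identities gives $B_+-B_-=2\pi i\kappa F'b$, so $B=\kappa\,\cC(F'b)$ by Liouville's theorem. Averaging them gives
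\[
-\kappa y=b+\kappa\big(H(F'b)-bHF'\big)=b+\kappa K_bF' .
\]
This is \eqref{WF} for $k\ge2$. For $k=1$ we use in addition that $K_vF'=\int F'=0$.

Since $K_b(vu)=vK_bu-b\int u+\int bu$, it follows from \eqref{WF} that
\begin{equation}\label{WL}
W_kL_ku=vW_ku+\int b_ku\,dv .
\end{equation}
The right side is $vwu$ plus the integral operator with the real symmetric kernel $(vb_k(v)-v'b_k(v'))/(v-v')$ applied to $u$. Hence $W_kL_k$ is symmetric, and $Q$ is conserved by the linearized equation.

Next we compute $W_1m$. We have $L_1m=-\eps F'$, so \eqref{WF} and \eqref{WL} give $\eps b_1=vW_1m+\int b_1m$. Subtracting the value at $v=0$, we obtain
\begin{equation}\label{Wm}
W_1m=\eps p,\qquad p(v)=K_{b_1}(v,0),\qquad \int pm\,dv=-1+O(\eps).
\end{equation}
The last relation is the first one evaluated at $v=0$, where $wm=1$. By \eqref{Kbd}, $p$ and $p'$ are bounded.

\medskip
{\it Step 2. Positivity.} We show that
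\begin{equation}\label{coer}
q_k(u)\ge c\|u\|^2\qquad\text{if $|k|\ne1$, or if $|k|=1$ and $\textstyle\int u\,dv=0$.}
\end{equation}
For $k=0$ and for large $|k|$ this is clear from \eqref{Kbd}. The remaining finitely many forms are norm continuous in $\eps$, so we may assume $\eps=0$.

Put $(\Delta,\sigma)=(D_k,\kappa F')$ for $k\ge2$, and $(\Delta,\sigma)=(-M,m)$ for $k=1$. In both cases $\Delta_\pm=P\mp i\pi\sigma$ with $P$ real. By (A2) and \eqref{D1}, $\Delta$ has no zeros in either closed half-plane. Squaring $\cC_+u$ for real $u$ yields the classical identity $|Hu|^2=\pi^2|u|^2+2H\re(\bar uHu)$, which then holds for complex $u$ as well. Using it and the antisymmetry of $H$, we find
\begin{align}
\int\frac{w\,|Pu+\sigma Hu|^2}{|\Delta_+|^2}\,dv&=\int w|u|^2dv-2\int\beta\re(\bar uHu)\,dv\nonumber\\
&=\int\bar u\,(w+K_\beta)u\,dv,\label{square}
\end{align}
where
\[
\beta=-w\sigma\re(1/\Delta_+)+H\big(w\sigma^2/|\Delta_+|^2\big).
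\]
For $k\ge2$ we have $\beta=b_k$ by definition. For $k=1$ we insert $D_1(z)=z\Delta(z)$ and $y=v(wm-1)$ in \eqref{defb} and get
\[
b-\beta=\re(1/\Delta_+)-H\big(m/|\Delta_+|^2\big).
\]
Now $1/\Delta=z/D_1=z+O(1/|z|)$ at infinity, because $\int F'=0$. Moreover, $\im(1/\Delta_+)=\pi m/|\Delta_+|^2$. Therefore $1/\Delta-z=\cC(m/|\Delta_+|^2)$, and so $b-\beta=v$. Thus $\beta=b_k$ in all cases, and \eqref{square} shows that $q_k\ge0$. The identity extends by density to all $u$ with $\|u\|<\infty$.

Suppose that $q_k(u)=0$. Then
\[
\Delta_-\cC_+u-\Delta_+\cC_-u=2\pi i(Pu+\sigma Hu)=0,
\]
so $\cC u/\Delta$ extends to an entire function. The function $\cC u$ is bounded in $L^2$ on horizontal lines. For $k\ge2$, $1/\Delta$ is bounded, so the entire function vanishes and $u=0$. For $k=1$ we have $|1/\Delta|\le C(1+|z|)$, so the entire function is constant and $u$ is a multiple of $m$. If also $\int u=0$, then $u=0$. By \eqref{Kbd}, $q_k$ is a compact perturbation of the coercive form $\int w|u|^2$. Since it is strictly positive on the subspace in question, \eqref{coer} follows.

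Combining \eqref{dec}, \eqref{Wm} and \eqref{coer}, we conclude that
\begin{equation}\label{Qbd}
c\|r\|^2-C|\eps||\alpha|^2\le Q(g)\le C\big(\|r\|^2+|\eps||\alpha|^2\big).
\end{equation}

\medskip
{\it Step 3. The nonlinear evolution of $Q$.} Let $W$ act as $W_k$ on the $k$-th mode, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(dx\,dv/2\pi)$. By Step 1, $Wg=Wr+\eps\psi p$ and
\[
-\frac12\frac{dQ}{dt}=\langle Wg,E\partial_vg\rangle=\langle Wr,E\partial_vr\rangle+\eps\langle\psi p,E\partial_vg\rangle+\langle Wr,E\psi m'\rangle .
\]
We integrate by parts in $v$ in the first two terms. The weight $w$ is independent of $k$, so its contribution to the first term is $-\frac12\langle w'r,Er\rangle$. By \eqref{Kbd}, the contribution of the kernels is at most $C\|r\|\|Er\|$. The second term is at most $C|\eps|\|g\|^3$. In the third term we replace $E$ by $-(1+\eps)\partial_x\psi$, with an error $C|\alpha|\|r\|^2$. Since $\psi\partial_x\psi$ contains only the modes $\pm2$, we obtain
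\begin{equation}\label{dQ}
\Big|\frac{dQ}{dt}\Big|\le C\|g\|\big(\|r\|^2+|\eps|\|g\|^2\big)+C|\alpha|^2|\ell|,\qquad \ell=\int(W_2m')\,\hat g_2\,dv .
\end{equation}
Here $W_2m'$ is bounded in $W^{1,\infty}$. In particular, $|\ell|\le C\|r\|$.

We now set up a continuity argument. Let $\Lambda\ge2$ be chosen below, and let $\Lambda\eta_0\le1$. Let $T\le\eta h^{-2}$ be maximal such that
\begin{equation}\label{boot}
|\alpha|\le2h^2,\qquad \|r\|\le\Lambda\eta h^{5/2}\qquad\text{on }[0,T].
\end{equation}
Then $\|g\|+\|E\|_\infty\le Ch^2$ on $[0,T]$. The constants $C$ in what follows do not depend on $\Lambda$.

Phase mixing makes $\ell$ smaller on average than its pointwise bound. We claim that on every interval $I\subset[0,T]$ of length at most $1/h$,
\begin{equation}\label{smooth}
\|\ell\|_{L^2(I)}\le C\Lambda\eta h^{5/2}.
\end{equation}
Let $t_0$ be the left endpoint of $I$, and let $\vartheta\in W^{1,\infty}(\R)$. Since $\hat g_2=\hat r_2$, Duhamel's formula for \eqref{modes} gives
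\begin{equation}\label{volt}
\int\vartheta\hat g_2(t)\,dv=S_\vartheta(t)+\int_{t_0}^t\Gamma_\vartheta(t-s)\hat\rho_2(s)\,ds,
\end{equation}
where $\Gamma_\vartheta(t)=\frac i2\int\vartheta F'e^{-2ivt}dv$ and
\begin{align*}
S_\vartheta(t)={}&\int\vartheta e^{-2iv(t-t_0)}\hat r_2(t_0)\,dv-\int_{t_0}^t\!\int\vartheta m'e^{-2iv(t-s)}(E\psi)^\wedge_2(s)\,dv\,ds\\
&+\int_{t_0}^t\!\int\big(\vartheta'-2i(t-s)\vartheta\big)e^{-2iv(t-s)}(Er)^\wedge_2(s)\,dv\,ds .
\end{align*}
By Minkowski's inequality and Plancherel's theorem,
\[
\|S_\vartheta\|_{L^2(I)}\le C_\vartheta\Big(\|r(t_0)\|+\int_I\|E\|_\infty\big(|\alpha|+h^{-1}\|r\|\big)ds\Big)\le C_\vartheta\Lambda\eta h^{5/2},
\]
where $C_\vartheta\le C\|\vartheta\|_{W^{1,\infty}}$ and we used $h^{1/2}\le\eta$. Also $\|\Gamma_\vartheta\|_{L^1}\le C_\vartheta$, since $\vartheta F'\in H^1$.

For $\vartheta=1$, \eqref{volt} is a Volterra equation for $\hat\rho_2$, with symbol
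\[
1-\int_0^\infty\Gamma_1(t)e^{2i\zeta t}dt=D_2(\zeta).
\]
As $|D_2|\ge c$ for $\im\zeta\ge0$, the Paley--Wiener theorem gives $\|\hat\rho_2\|_{L^2(I)}\le C\|S_1\|_{L^2(I)}$. Using \eqref{volt} again with $\vartheta=W_2m'$ proves \eqref{smooth}.

By the Cauchy--Schwarz inequality, $\int_I|\alpha|^2|\ell|\,dt\le C\Lambda\eta h^6$. We can cover $[0,T]$ by at most $2\eta/h$ such intervals. Hence \eqref{dQ} implies, for $t\le T$,
\[
|Q(t)-Q(0)|\le C\Lambda^2\eta^3h^5+C\Lambda\eta^2h^5\le C\Lambda\eta^2h^5 .
\]
Together with \eqref{Qbd} this gives $\|r\|\le C\Lambda^{1/2}\eta h^{5/2}$. We now fix $\Lambda$ so large that
\begin{equation}\label{rimp}
\|r(t)\|\le\tfrac12\Lambda\eta h^{5/2}\qquad\text{on }[0,T].
\end{equation}

\medskip
{\it Step 4. The resonant layer.} It remains to control $\alpha$. For $v_0\le R\le2v_0$ let
\[
J_R(f)=\big\|(F(0)-f)_+\big\|_{L^2(\T\times[-R,R],\,dx\,dv/2\pi)} .
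\]
The density $f$ is transported by an area-preserving flow. During $[0,T]$ this flow changes velocities by at most $Ch^2T\le C\eta_0$, which is less than $v_0$ if $\eta_0$ is small. Therefore
\begin{equation}\label{cas}
J_{v_0}(f(t))\le J_{2v_0}(f(0)),\qquad J_{v_0}(f(0))\le J_{2v_0}(f(t)).
\end{equation}

By \eqref{dec}, $|J_R(f)-J_R(F+m\psi)|\le\|r\|$. On $[-2v_0,2v_0]$ we have $F(v)-F(0)\ge cv^2$. Hence the two functions
\[
\big(F(0)-F-m\psi\big)_+\qquad\text{and}\qquad m(0)\big(-v^2/2-\psi\big)_+
\]
are supported there in the layer $|v|\le C|\alpha|^{1/2}$. In this layer they differ by $O(|\alpha|^{3/2})$. By scaling, the $L^2$ norm of the second function equals $\lambda|\alpha|^{5/4}$, where $\lambda\ge c$ is independent of $\alpha$ and $R$. Thus
\[
\big|J_R(f)-\lambda|\alpha|^{5/4}\big|\le\|r\|+C|\alpha|^{7/4}.
\]
Inserting this in \eqref{cas}, we find
\[
\lambda\Big||\alpha(t)|^{5/4}-|\alpha(0)|^{5/4}\Big|\le\|r(0)\|+\|r(t)\|+Ch^{7/2}\le C\Lambda\eta h^{5/2}.
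\]
For small $\eta_0$ this gives $|\alpha|\le\frac32h^2$ on $[0,T]$. In view of \eqref{rimp}, both inequalities in \eqref{boot} are strict. Hence $T=\eta h^{-2}$, and \eqref{claim} follows.
\end{proof}

\section{Comparison with the Linear Evolution}

From now on $\eps>0$. We show that the solution follows the growing mode until it has size $c\gamma^2$, and that it then satisfies the hypotheses of Theorem \ref{thm1}.

For $|\im\zeta|\ge\gamma$ let $A_\zeta=\int\hat g_1(v)(v-\zeta)^{-1}dv$. Thus $A_+=A_z$, and we put $A_-=A_{\bar z}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{Azeta}
|A_\zeta-\alpha M(\zeta)|\le C|\im\zeta|^{-1/2}\|r\|,\qquad |A_\zeta|\le CN .
\end{equation}
By \eqref{modes} and an integration by parts,
\[
\dot A_\zeta+i\zeta A_\zeta+iD_1(\zeta)\hat\rho_1=-(E\psi)^\wedge_1\,\cC m'(\zeta)-\int\frac{(Er)^\wedge_1}{(v-\zeta)^2}\,dv .
\]
Since $\|E\|_\infty\le CN$ and $\|r\|\le\gamma^{1/2}N$, it follows that
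\begin{equation}\label{dA}
\big|\dot A_\zeta+i\zeta A_\zeta+iD_1(\zeta)\hat\rho_1\big|\le C\gamma^{-1}N^2 .
\end{equation}
We have $D_1(z)=D_1(\bar z)=0$, so in the linear evolution $|A_\pm|$ is proportional to $e^{\pm\gamma t}$. The nonlinear term in \eqref{dA} can compete with the linear one only when $N$ reaches order $\gamma^2$. From \eqref{Qbd} and \eqref{dQ} we also get
\begin{equation}\label{QN}
|Q|\le C\gamma N^2,\qquad |\dot Q|\le C\gamma^{1/2}N^3,\qquad N^2\le C\big(|\alpha|^2+\gamma^{-1}|Q|\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\it Step 1.} We first prove that
\begin{equation}\label{NA}
N^2\le C\big(|A_+|^2+|A_-|^2+\gamma^{-1}|Q|\big).
\end{equation}
The function $\varphi_+=F'/(v-z)$ satisfies $\int\varphi_+=1$ and $L_1\varphi_+=z\varphi_+$. By \eqref{WL}, $W_1\varphi_+=\mu/(v-z)$ for a constant $\mu$. We evaluate this at $v=0$, where $\varphi_+$ vanishes. Using $\varphi_+=m+zm/(v-z)$ and \eqref{Wm}, we get
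\[
\mu=-z\int p\varphi_+\,dv=-z\Big(\int pm\,dv+z\,\cC(pm)(z)\Big)=z\big(1+O(\eps)\big).
\]
Let $\varphi=\re\varphi_+$. We have $\gamma\int F'|v-z|^{-2}dv=\im\cC F'(z)=0$. Also $\int F'(v-z)^{-2}dv=M(z)+zM'(z)$ and $zM(z)=-\eps$. Therefore
\[
q_1(\varphi)=\tfrac12\re\Big(\mu\int\frac{F'}{(v-z)^2}\,dv\Big)=-\frac\eps2+O(\eps^2).
\]
Moreover, $\int(W_1\varphi)\hat g_1\,dv=\frac12(\mu A_++\bar\mu A_-)$. Since $\hat g_1-\hat\rho_1\varphi$ has integral zero, \eqref{coer} gives
\[
0\le q_1(\hat g_1-\hat\rho_1\varphi)\le q_1(\hat g_1)+C\eps|\hat\rho_1|\big(|A_+|+|A_-|\big)-\frac\eps4|\hat\rho_1|^2 .
\]
By \eqref{coer} we also have $2q_1(\hat g_1)\le Q$. Hence $|\alpha|^2$ is bounded by the right side of \eqref{NA}, and \eqref{NA} follows from the last inequality in \eqref{QN}.

\medskip
{\it Step 2.} Let $\delta=N(0)$. We shall choose first $\Lambda\ge2$ large, then $\theta>0$ small, and finally $\eps$ small. We take the constant in \eqref{generic} to be at most $\theta^2$. By \eqref{Azeta}, both $\delta$ and $|A_+(0)|$ are then at most $C\theta^2\gamma^2$. Let $t_*$ be maximal such that
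\begin{equation}\label{boot2}
N\le\Lambda(\delta+|A_+|),\qquad \tfrac12|A_+(0)|\le|A_+|\le\theta\gamma^2\qquad\text{on }[0,t_*).
\end{equation}
On this interval $N^2\le6\Lambda^2\theta\gamma^2|A_+|$. If $\Lambda^2\theta$ is small, \eqref{dA} yields
\begin{equation}\label{growth}
\Big|\frac d{dt}\log|A_+|-\gamma\Big|\le\frac{CN^2}{\gamma|A_+|}\le\frac\gamma2 .
\end{equation}
In particular, $|A_+|$ is increasing, $t_*<\infty$, and
\[
\int_0^tN^2ds\le12\Lambda^2\theta\gamma|A_+(t)|\le\gamma|A_+(t)| .
\]
Integrating \eqref{dA} for $\zeta=\bar z$, and the bound on $\dot Q$ in \eqref{QN}, we obtain
\begin{equation}\label{Qsmall}
|A_-|\le C(\delta+|A_+|),\qquad \gamma^{-1}|Q|\le C\delta^2+C\Lambda\gamma^{1/2}(\delta+|A_+|)^2 .
\end{equation}
For $\Lambda\gamma^{1/2}\le1$, \eqref{NA} now gives $N\le C_1(\delta+|A_+|)$, with $C_1\ge1$ independent of $\Lambda$ and $\theta$. We take $\Lambda=2C_1$. Then the interval in \eqref{boot2} can only end because $|A_+(t_*)|=\theta\gamma^2$.

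The formula for $t_*$ follows by integrating the first inequality in \eqref{growth}, since
\[
\int_0^{t_*}\frac{N^2}{\gamma|A_+|}\,dt\le\frac{C\Lambda^2}{\gamma^2}\Big(\frac{\delta^2}{|A_+(0)|}+\theta\gamma^2\Big)\le C .
\]

\medskip
{\it Step 3.} At time $t_*$ we have $\delta\le C\theta|A_+|$. By \eqref{Azeta}, \eqref{QN} and \eqref{Qsmall},
\[
|A_+|^2\le CN^2\le C|\alpha|^2+C\big(\theta^2+\Lambda\gamma^{1/2}\big)|A_+|^2 .
\]
For small $\theta$ and $\eps$ this gives $|\alpha(t_*)|\ge c\theta\gamma^2$. By \eqref{Eal}, this is the lower bound on the field.

For small $\theta$, \eqref{boot2} also gives $N\le\gamma^2$ on $[0,t_*]$. Thus $|\alpha(t_*)|\le\gamma^2$ and $\|r(t_*)\|\le\gamma^{5/2}$. Theorem \ref{thm1} applies with initial time $t_*$, with $\eta=\eta_0$, and with $h$ a sufficiently large fixed multiple of $\gamma$. It yields
\begin{equation}\label{Nbound}
N(t)\le C\gamma^2\qquad\text{for }0\le t\le t_*+c\gamma^{-2}.
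\end{equation}
Since $\|E\|_\infty\le CN$, the proof is complete.
\end{proof}

The argument shows why the Hopf law $\gamma^{1/2}$ fails. A wave of amplitude $\alpha$ lowers $Q$ by an amount of order $\gamma|\alpha|^2$. An amplitude equation with a regular cubic term would balance this gain against a cost of order $|\alpha|^4$. However, the wave would also push $f$ below its local minimum $F(0)$ in a layer of width $|\alpha|^{1/2}$, and the flow cannot do that. The correction $r$ needed to prevent it costs at least $c|\alpha|^{5/2}$. The two terms balance at $|\alpha|\sim\gamma^2$.

\section{Behavior after Saturation}

The bounds proved so far would still allow the solution to return to the equilibrium. We shall see that the limiting wave would then leave the speed of every particle unchanged. The following lemma rules this out. It is a version of Hopf rigidity; see \cite{BP} for related results on Newton equations without conjugate points.

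\begin{lemma}\label{rigid}
Let $a:\R\to\C$ be continuous with $|a(\tau)|\le Ce^{-|\tau|/2}$, and let $\Phi=ae^{ix}+\bar ae^{-ix}$. If every solution of $X''=-\partial_x\Phi(\tau,X)$ satisfies $|X'(+\infty)|=|X'(-\infty)|$, then $a\equiv0$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $a$. In the variables $(X-\tau X',X')$ the equation is Hamiltonian, and the $C^2$ norm of its vector field decays exponentially in $|\tau|$. Hence the solutions are labeled by $(y,u)\in\T\times\R$, with $X=y+u\tau+o(1)$ as $\tau\to-\infty$. For each $\tau$, the map $(y,u)\mapsto(X(\tau),X'(\tau))$ is an area-preserving diffeomorphism. Moreover, $|\partial_yX|\le C(1+|\tau|)$ and $|X'-u|\le C$. The outgoing velocity $X'(+\infty)$ is continuous in $(y,u)$. It equals $\pm u$ by assumption, and it equals $u$ for large $|u|$. By connectedness of the sets $\{u>0\}$ and $\{u<0\}$, it equals $u$ everywhere.

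For fixed $u$, consider the action
\[
\mathcal S_u[Y]=\int_\R\Big(\tfrac12(Y'-u)^2-\Phi(\tau,Y)\Big)d\tau
\]
on curves with $Y'-u\in L^2(\R)$. Its average over the straight lines $y+u\tau$, $y\in\T$, is zero, so its infimum is at most zero. The infimum is attained, by the direct method and dominated convergence. A minimizer solves the equation and has incoming velocity $u$. On the other hand, along the solutions with incoming velocity $u$,
\[
\partial_y\,\mathcal S_u[X]=\big[(X'-u)\,\partial_yX\big]_{\tau=-\infty}^{\tau=+\infty}=0,
\]
because $X'-u$ decays exponentially at both ends. So all these solutions are minimizers, and $\mathcal S_u[X]\le0$ for every $(y,u)$.

We integrate this inequality over $\T\times[-R,R]$. If $\Omega_R(\tau)$ denotes the image of this set at time $\tau$, we get
\begin{equation}\label{calabi}
\frac12\int_\R\int_{\T\times[-R,R]}(X'-u)^2\,dy\,du\,d\tau\le\int_\R\int_{\Omega_R(\tau)}\Phi(\tau,x)\,dx\,dv\,d\tau .
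\end{equation}
Let $\omega(R)$ be the supremum of $|X'(\tau)-u|$ over all $\tau$, $y$ and $|u|\ge R/2$. We have
\[
X'(\tau)-u=2\im\int_{-\infty}^\tau a(s)\,e^{i(X(s)-us)}e^{ius}\,ds,
\]
and the middle factor is uniformly Lipschitz. Approximating $a$ in $L^1$ by smooth compactly supported functions and integrating by parts, we see that $\omega(R)\to0$ as $R\to\infty$.

For large $R$, the set $\Omega_R(\tau)$ differs from $\T\times[-R,R]$ only within the strips $||v|-R|\le\omega(R)$. Since $\Phi$ has mean zero in $x$, the right side of \eqref{calabi} is at most $C\omega(R)$. Letting $R\to\infty$ shows that $X'\equiv u$ for all solutions. Hence $\partial_x\Phi\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We use the time variable $\tau=\gamma(t-t_*)$. All limits are taken along the sequence.

\medskip
{\it Step 1. Compactness.} Since $|A_+(0)|\le CN(0)=o(\gamma^2)$, we have $\gamma t_*\to\infty$. Hence \eqref{Nbound} holds on any compact $\tau$-interval once $\eps$ is small enough. By \eqref{Qsmall} and the bound on $\dot Q$ in \eqref{QN}, $\gamma^{-5}Q\to0$ locally uniformly in $\tau$.

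Fix $R\ge1$ and let $\zeta=iR\gamma$. For small $\eps$ we have $|M(\zeta)|\ge c$ and $|D_1(\zeta)|\le CR\gamma$. By \eqref{dA}, the function $\gamma^{-2}A_\zeta/M(\zeta)$ is $CR$-Lipschitz in $\tau$. By \eqref{Azeta}, it is within $CR^{-1/2}$ of $\gamma^{-2}\alpha$. As $R$ is arbitrary, the Arzel\`a--Ascoli theorem gives a subsequence along which $\gamma^{-2}\alpha$ converges locally uniformly to a continuous function $a$. The convergence of the field follows from \eqref{Eal} and $\|r\|\le C\gamma^{5/2}$. Any such limit satisfies $|a|\le C$ and $a(0)\ne0$.

By \eqref{dA}, we may also assume that $\gamma^{-2}A_\pm$ converge locally uniformly to Lipschitz functions $B_\pm$. Let $\nu(\tau)=\limsup\gamma^{-2}N$. By \eqref{Azeta}, \eqref{QN} and \eqref{NA}, the three quantities $\nu$, $|a|$ and $|B_+|+|B_-|$ are comparable. Passing to the limit in \eqref{dA}, with the help of \eqref{NA}, we obtain for almost every $\tau$
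\begin{equation}\label{dB}
\Big|\frac d{d\tau}|B_\pm|^2\mp2|B_\pm|^2\Big|\le C\big(|B_+|+|B_-|\big)^3 .
\end{equation}
For $\tau\le0$, \eqref{boot2} and \eqref{growth} give $\nu(\tau)\le Ce^{\tau/2}$.

\medskip
{\it Step 2. A small wave decays exponentially.} Suppose that $\limsup_{\tau\to+\infty}|a|<c$. If $c$ is small enough, depending only on the family $F_\eps$, the right side of \eqref{dB} is at most $\frac12(|B_+|^2+|B_-|^2)$ for large $\tau$. Then
\[
\frac d{d\tau}\big(|B_+|^2-|B_-|^2\big)\ge|B_+|^2+|B_-|^2 .
\]
Since $B_+$ is bounded, this forces $|B_+|\le|B_-|$ for large $\tau$. By \eqref{dB} again, $\frac d{d\tau}|B_-|^2\le-|B_-|^2$ there. Consequently,
\begin{equation}\label{decay}
|a(\tau)|\le\nu(\tau)\le Ce^{-|\tau|/2}\qquad\text{for all }\tau\in\R,
\end{equation}
where from now on $C$ may depend on the sequence.

\medskip
{\it Step 3. Contradiction.} The rescaled density
\[
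G(\tau,x,u)=\gamma^{-2}\big(f(t_*+\tau/\gamma,x,\gamma u)-F(0)\big)
\]
is constant along the area-preserving flow of $X'=U$, $U'=\gamma^{-2}E$. We normalize this flow to be the identity at $\tau=0$. By Gronwall's lemma it converges, uniformly on compact time intervals, to the flow $(X,U)$ of the force $-\partial_x\Phi$. By \eqref{decay}, the limiting flow satisfies $|U(\tau)-U(0)|\le C$ for all $\tau$.

The function $\gamma^{-2}r(x,\gamma u)$ has $L^2$ norm at most $C\gamma^{-5/2}\|r\|\le C\gamma^{-2}N$. Hence \eqref{dec} and Taylor's formula give, for every $R$ and $\tau$,
\[
\limsup\big\|G(\tau)-\tfrac12m(0)u^2\big\|_{L^2(\T\times[-R,R])}\le C_R\,\nu(\tau).
\]
Comparing the values of $G$ along the flow at the times $\tau$ and $-\tau$, we obtain in the limit
\[
\big\|U(\tau)^2-U(-\tau)^2\big\|_{L^2(\T\times[-R,R])}\le C_R\big(\nu(\tau)+\nu(-\tau)\big).
\]
The right side tends to zero as $\tau\to\infty$. Therefore $|U(+\infty)|=|U(-\infty)|$ for almost every trajectory, and by continuity for every trajectory. Lemma \ref{rigid} gives $a\equiv0$, which contradicts $a(0)\ne0$.
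\end{proof}

\end{document}
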